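\documentclass[reqno,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\begin{document}

\begin{center}
{\bf\Large Resonance Transitions in the Planar Restricted Circular Three Body Problem for All Small Mass Ratios}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine, up to constant factors and for all small mass ratios $\mu$, when a comet near the orbit of Jupiter can move between resonances in the Planar Restricted Circular Three Body Problem. Away from Jupiter's Hill sphere, the answer for non-crossing orbits depends on the number $\mu e/|a-1|^5$. If it is small, the comet is confined for all time. If it is large, the comet can pass between resonances in any order. This proves the resonance overlap criterion in this setting. At the Jacobi constants of the $L_1$ and $L_2$ necks the zone of transitions has width of exact order $\mu^{1/4}$. For Jacobi constants slightly below $3$, the interior and exterior resonances belong to one system of symbolic dynamics, with up to order $\mu^{-1/3}$ symbols, and every finite itinerary is followed by a symmetric periodic orbit. The proofs use no computer.
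\end{abstract}

\section{Introduction.}

Comets such as Oterma jump from one mean motion resonance with Jupiter to another. Koon, Lo, Marsden and Ross \cite{KLMR} explained this numerically within the Planar Restricted Circular Three Body Problem (PCR3BP). Wilczak and Zgliczy\'nski \cite{WZ,WZ2} proved, with computer assistance, that for the mass ratio $\mu=0.0009537$ and the Jacobi constant $C=3.03$ a comet can move in any order between five resonances. They also found infinitely many symmetric periodic orbits.

Behind these results is a general question: given $\mu$ and $C$, between which resonances can a comet move? Astronomers answer it with Chirikov's resonance overlap criterion \cite{Ch,W,MW,HL}, which is heuristic. Let $a$ and $e$ be the semi-major axis and the eccentricity of the comet. We prove the following for all small $\mu$.

\begin{itemize}
\item Let $|a-1|$ be small and let $e/|a-1|$ be bounded by a number less than one. If $\mu e/|a-1|^5$ and $\mu^2/|a-1|^7$ are small, the comet never changes its resonance (Theorem~\ref{thm:barrier}).
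\item If $\mu e/|a-1|^5$ is large, $|a-1|\gg\mu^{1/3}$ and $e\gg\mu/|a-1|^2$, the comet can follow any itinerary of resonances whose jumps are at most a small multiple of this number (Theorem~\ref{thm:sym}).
\item For $C\ge3$, a comet that ever comes close to Jupiter stays within $O(\mu^{1/4})$ of Jupiter's orbit. For $C=3+O(\mu^{2/3})$, the range in which the necks at $L_1$ and $L_2$ open, there are transitions from a bounded number of Hill radii out to a distance of order $\mu^{1/4}$ (Theorem~\ref{thm:zone}).
\item For $C=3-\delta^2$ with $\mu^{1/3}\ll\delta\ll1$, the comet can also pass between the interior and the exterior resonances in any order. The zone of transitions has width of exact order $\max(\mu^{1/4},\delta)$ (Theorem~\ref{thm:zone}).
\end{itemize}

The threshold $\mu e\asymp|a-1|^5$ was predicted by Mustill and Wyatt \cite{MW}. At the smallest eccentricities, $e\asymp\mu/|a-1|^2$, it gives Wisdom's exponent $2/7$ \cite{W}. The scale $\mu^{1/4}$ appears in the heuristic theory of Hadden and Lithwick \cite{HL}. We know of no earlier proof of these thresholds in the PCR3BP.

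The closest rigorous results are the following. Bolotin and MacKay \cite{BM} fix $C<3$ and finitely many Kepler arcs through Jupiter, and shadow chains of these arcs as $\mu\to0$; see also \cite{FNS,GLS}. Homoclinic orbits to the Lyapunov orbits for small $\mu$ are studied in \cite{LMS,LS}. Galante and Kaloshin \cite{GK} exclude invariant curves at high eccentricity in the Sun--Jupiter system, with computer assistance. F\'ejoz and Guardia \cite{FG} verify the overlap criterion in model Hamiltonians. The new feature here is that $C$ and the resonances vary with $\mu$, and that the conditions for transitions and for confinement match.

The method rests on two observations.
\begin{itemize}
\item The return map from one opposition to the next is a fast twist combined with a kick at conjunction. This is the encounter map of \cite{HP,DQT}. We justify it with uniform real and complex estimates, and show that the kick never vanishes identically.
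\item If the product of twist and kick is small, Moser's theorem applies. If it is large, curves are stretched across many resonances, as in the anti-integrable limit \cite{AA}. Following curves that start on the fixed set of the reversing symmetry, as in \cite{WZ2}, gives symmetric periodic orbits. Changes of side come from close flybys, as in \cite{BM}.
\end{itemize}

Section~\ref{sec:system} fixes the notation and Section~\ref{sec:passage} studies one passage by Jupiter. Confinement is proved in Section~\ref{sec:kam} and the symbolic dynamics in Section~\ref{sec:sym}. Section~\ref{sec:zone} describes the zone of transitions and says what remains open. The Appendix treats the kick.

\section{Short description of the system.}\label{sec:system}

Place the Sun at $0$ and Jupiter at $1$ in the rotating complex plane. The comet obeys
\begin{equation}\label{eq:motion}
\ddot q+2i\dot q=\nabla\Omega,\qquad
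\Omega=\frac{|q|^2}2+\frac1{|q|}+\mu U+\frac\mu2,\qquad
U=\frac1{|q-1|}-\re q-\frac1{|q|}.
\end{equation}
The Jacobi constant is $C=2\Omega-|\dot q|^2$. This is the normalization of \cite{KLMR,WZ2}, with the origin moved to the Sun.

\subsection{Osculating elements and resonances.}

Let $a,e$ be the elements of the Kepler orbit, with unit central mass, through the position $q$ and the velocity $\dot q+iq$. We use them only for direct orbits with $e,|a-1|\le1/10$. Let $\lambda$ be the mean longitude and $-\gamma$ the longitude of the perihelion, both measured from Jupiter. Put
\[
L=\sqrt a,\qquad \Gamma=L\bigl(1-\sqrt{1-e^2}\bigr),\qquad \zeta=\sqrt{2\Gamma}\,e^{i\gamma}.
\]
In Poincar\'e's canonical variables $(L,\lambda)$, $(\Gamma,\gamma)$ the Hamiltonian is $h(L)+\Gamma-\mu U=(\mu-C)/2$, where $h=-1/(2L^2)-L$. Hence
\begin{equation}\label{eq:ham}
\dot\lambda=h'(L)-\mu U_L,\qquad \dot L=\mu U_\lambda,\qquad
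\dot\zeta=i\zeta-2i\mu U_{\bar\zeta}.
\end{equation}
The last equation means $\dot\Gamma=\mu U_\gamma$, $\dot\gamma=1-\mu U_\Gamma$.

Write $\log q=\xi_1+i\xi_2$ and $w=\zeta e^{i\lambda}$. The classical expansions of elliptic motion give
\begin{equation}\label{eq:xi}
\xi_1=2(L-1)-\re w+O_2,\qquad \xi_2=\lambda+2\im w+O_2,
\end{equation}
where $O_2$ denotes analytic functions of $(L-1,\re w,\im w)$ vanishing to second order at $0$. Since $|q-1|^2=(e^{\xi_1+i\xi_2}-1)(e^{\xi_1-i\xi_2}-1)$, we have
\begin{equation}\label{eq:U}
U=B(\xi)V(\xi)+B_1(\xi),\qquad V=(\xi_1^2+\xi_2^2)^{-1/2},
\end{equation}
with $B,B_1$ analytic near $\{0\}\times[-\pi,\pi]$ and $B(0)=1$. We write $V_j=\partial V/\partial\xi_j$.

The \emph{side} of the comet is $\sigma=\operatorname{sign}(a-1)$ and its \emph{index} is $\nu=|a^{-3/2}-1|^{-1}$. Thus $h'=-\sigma/\nu$ and $|a-1|=\frac2{3\nu}(1+O(1/\nu))$. An integer value $\nu=p$ is the resonance $(p-\sigma):p$. For example, $3:2$ has $\sigma=-1$, $p=2$, and $2:3$ has $\sigma=1$, $p=3$.

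On each side, $\Phi=-h-3/2$ is an analytic function of $1/\nu$, and the energy relation reads
\begin{equation}\label{eq:energy}
\Phi(\nu)=\Gamma+c-\mu U,\qquad c=\frac{C-3-\mu}2,\qquad
\Phi(\nu)=\frac1{6\nu^2}+O(\nu^{-3}).
\end{equation}
Let $a_p$ be the semi-major axis of the resonance $(\sigma,p)$. Its eccentricity $e_p$ on the level $C$ is defined, when it exists, by Tisserand's relation $1/a_p+2\sqrt{a_p(1-e_p^2)}=C$. If $e_p=O(1/p)$, then
\begin{equation}\label{eq:tiss}
e_p^2\,(1+O(1/p))=2\Phi(p)-(C-3),\qquad 2\Phi(p)=\tfrac34(a_p-1)^2+O(p^{-3}).
\end{equation}

\medskip\noindent{\bf Notation:}
We work at indices comparable to a large number $N$, with $\eps=\mu N^3$ small. The constants in $O$, $\lesssim$ and $\asymp$ do not depend on $\mu$, $C$, $N$ or the orbit. The theorems contain a large constant $K$, chosen last, and their hypotheses force $N\to\infty$ and $\eps\to0$ as $K\to\infty$. The symbol $o(1)$ refers to this limit and is uniform.

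\subsection{The Poincar\'e map.}

An \emph{opposition} is a point of the level $C$ with $\lambda=\pi$. Let $\Sigma$ be the set of oppositions and $P$ the first return map. On $\Sigma$ the function $U$ and its derivatives are bounded. So, on each side and in our range of indices, (\ref{eq:energy}) determines $L$ from $\zeta$, and $\zeta$ is a coordinate on $\Sigma$. Define functions of $\Gamma$ by
\[
\Phi(n)=\Gamma+c,\qquad m=n+\frac3\pi\,\mu n^3\log n .
\]
On $\Sigma$ we have $\nu=n+O(\eps)$ and $m=\nu(1+o(1))$. Lemma~\ref{lem:drift} will show that, in the absence of close encounters, the time between the two conjunctions adjacent to an opposition is $2\pi m+O(\eps)$. So $m$ is the index corrected for the attraction of Jupiter. For $\zeta\neq0$ we also put
\[
\varphi=\arg(\sigma\zeta)+\pi m,\qquad \psi=\arg(\sigma\zeta)-\pi m .
\]
These are the predicted phases of $\sigma\zeta$ at the next and at the previous conjunction.

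\subsection{The reversing symmetry.}

If $q(t)$ is a solution, so is $\bar q(-t)$. The corresponding involution is $R(L,\lambda,\zeta)=(L,-\lambda,\bar\zeta)$. The oppositions with real $\zeta$ belong to $\Fix(R)$. An orbit that meets $\Fix(R)$ at two different times is periodic and $R$-symmetric.

\section{The passage from one opposition to the next.}\label{sec:passage}

Fix a small $\theta>0$ and a large $\Lambda$; constants may depend on them. Put
\[
d=\frac2{3N},\qquad s=-\sigma\lambda\in[-\pi,\pi],\qquad D=|s|+d .
\]
Let $\U$ be the set of points on the side $\sigma$ with
\[
|\nu-N|\le\theta N,\qquad |\zeta|\le2d,\qquad |q-1|\ge\theta d .
\]
By (\ref{eq:xi}), the first two conditions give $\xi_1=O(d)$ and $|\xi_2-\lambda|\le5d$. Hence the third is automatic for $|s|\ge10d$, and $|\xi|\asymp D$ in $\U$. Therefore $U=O(D^{-1})$ in $\U$, and its first derivatives are $O(D^{-2})$. From (\ref{eq:ham}),
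\begin{equation}\label{eq:dtds}
\frac{dt}{ds}=\frac{\nu}{1+\sigma\mu\nu U_L}=\nu+O\Bigl(\frac{\mu N^2}{D^2}\Bigr).
\end{equation}
So $s$ increases along orbits in $\U$. We will often use $\int D^{-2}ds\lesssim N$ and $\int D^{-1}ds\lesssim\log N$.

\begin{lem}\label{lem:drift}
Consider an orbit segment in $\U$ that runs from $s_1$ to $s_2$ and has index $N$ at one of its points.
\begin{enumerate}
\item[(a)] Along the segment, $L$ and $e^{-it}\zeta$ vary by $O(\mu N^2)=O(\eps d)$. In particular $\nu=N(1+O(\eps))$.
\item[(b)] If $|s_1|,|s_2|\le\Lambda d$, the segment takes the time $N(s_2-s_1)+O(\eps)$.
\item[(c)] If $s_1=-\pi$ and $|s_2|\le\Lambda d$, it takes the time $\pi m+Ns_2+O(\eps)$. If $|s_1|\le\Lambda d$ and $s_2=\pi$, it takes the time $\pi m-Ns_1+O(\eps)$. In each case $m$ is evaluated at the opposition.
\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{eq:ham}) and (\ref{eq:dtds}), the derivatives of $L$ and $e^{-it}\zeta$ with respect to $s$ are $O(\mu N/D^2)$. This gives (a). Part (b) follows from (a) and (\ref{eq:dtds}).

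In (c), by (b) and reversibility, we may assume that $s_1=-\pi$ and $s_2\le0$. By (a) we may take for $N$ the initial index. Equations (\ref{eq:xi}) and (\ref{eq:U}) give, for $s<0$,
\[
\sigma U_\lambda=-\sigma\xi_2|\xi|^{-3}+O(D^{-1})=-D^{-2}+O(dD^{-3}+D^{-1}).
\]
Moreover $d\Phi/ds=-h'\dot L\,dt/ds=\sigma\mu U_\lambda+O(\mu^2N/D^4)$, and the last term is $O(\mu d/D^3)$. Integration yields
\[
\Phi(\nu(s))-\Phi(N)=-\frac\mu D+\mu\,O\Bigl(\frac d{D^2}+\log\frac8D\Bigr).
\]
In particular $|\nu(s)-N|\lesssim\mu N^3/D$. Between $N$ and $\nu(s)$ we thus have $\Phi'=-(3N^3)^{-1}\bigl(1+O(1/N+\mu N^2/D)\bigr)$, and so
\[
\nu(s)=N+\frac{3\mu N^3}{D}+O\Bigl(\frac{\mu N^2}{D^2}+\mu N^3\log\frac8D\Bigr).
\]
The integral of the error term is $O(\eps)$. By (\ref{eq:dtds}) the time is
\[
N(\pi+s_2)+3\mu N^3\log N+O(\eps)=\pi m+Ns_2+O(\eps).\qedhere
\]
\end{proof}

For $z=\rho e^{i\varphi}$ define the \emph{limit curve}
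\[
\chi_z(t)=1-\rho\cos(t+\varphi)+i\Bigl(-\frac32t+2\rho\sin(t+\varphi)\Bigr).
\]
It solves $\ddot\chi+2i\dot\chi=3\re\chi$. Changing $\varphi$ by $u$ translates its image by $\frac32iu$. If the curve avoids $0$, define the \emph{kick function}
\[
f(\rho,\varphi)=\int_{\mathbb R}\bigl(V_1(\chi_z(t))\sin(t+\varphi)+2V_2(\chi_z(t))\cos(t+\varphi)\bigr)\,dt .
\]
A superscript $+$ will denote values at the next opposition.

\begin{lem}\label{lem:passage}
Let an orbit start with index $N$, either at an opposition or at a point with $s=s_0$, $|s_0|\le\Lambda d$. Choose the initial time to be $t_0=-\pi m$ in the first case and $t_0=Ns_0$ in the second. Put $z=\sigma e^{-it_0}\zeta(t_0)/d$. Assume that $|z|\le8/5$ and that $|\chi_z(t)|\ge2\theta$ for $t_0\le t\le T$, where $T\le\infty$.
\begin{enumerate}
\item[(a)] The orbit stays in $\U$ until the time $T$ or the next opposition, whichever comes first. For bounded $t$ in this range,
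\[
q-1=\sigma d\,(\chi_z(t)+o(1)),\qquad \dot q=\sigma d\,(\dot\chi_z(t)+o(1)).
\]
\item[(b)] If $T=\infty$, then $m^+=N(1+o(1))$ and $\sigma\zeta^+e^{-i\pi m^+}=d\,(z+O(\eps))$.
\item[(c)] If $T=\infty$ and the orbit starts at an opposition, then $\arg z=\varphi$ and
\[
\Gamma^+-\Gamma=\frac\mu d\Bigl(|z|\bigl(f(|z|,\varphi)+o(1)\bigr)+O(\eps)\Bigr).
\]
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:drift}(a), the bounds on $\nu$ and $|\zeta|$ in the definition of $\U$ cannot be the first to fail. The bound on $|q-1|$ can fail only where $|s|\le10d$. While the orbit is in $\U$ and $s=O(d)$, Lemma~\ref{lem:drift} gives
\[
\lambda=-\tfrac32\sigma d\,(t+O(\eps)),\quad L-1=\tfrac12\sigma d\,(1+o(1)),\quad \zeta=\sigma d\,(ze^{it}+O(\eps)).
\]
Inserting this into (\ref{eq:xi}) gives the formula for $q$. The formula for $\dot q$ follows in the same way, since $\dot q$ is the velocity of the Kepler motion with the same elements. Hence $|q-1|\ge(2\theta-o(1))d$, the orbit does not leave $\U$, and (a) holds.

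If $T=\infty$, the next opposition occurs at the time $\pi m^++O(\eps)$ by Lemma~\ref{lem:drift}(c). Now (b) follows from Lemma~\ref{lem:drift}(a).

For (c), put $\hat\zeta=\sigma e^{-it}\zeta$, so that $\hat\zeta(t_0)=dz$. By (\ref{eq:ham}) and (\ref{eq:xi}),
\[
\frac{d\hat\zeta}{dt}=\sigma\mu e^{-it}\Bigl(e^{-i\lambda}(iU_{\xi_1}+2U_{\xi_2})+O(d/D^2)\Bigr).
\]
For bounded $t$, part (a) shows that this equals $\mu d^{-2}\bigl(e^{-it}(iV_1+2V_2)(\chi_z(t))+o(1)\bigr)$. For any $M\ge10$, the part of the orbit with $|s|\ge Md$ changes $\hat\zeta$ by $O(\mu d^{-2}/M)$. Therefore
\[
\hat\zeta^+-\hat\zeta(t_0)=\frac\mu{d^2}\Bigl(\int_{\mathbb R}e^{-it}(iV_1+2V_2)(\chi_z(t))\,dt+o(1)\Bigr).
\]
The real part of $e^{-i\varphi}$ times this integral is $f$. Since $\Gamma=|\hat\zeta|^2/2$, we obtain (c).
\end{proof}

The next lemma is proved in the Appendix.

\begin{lem}\label{lem:kick}
There are $\theta,\kappa_0>0$ such that $|\chi_z(t)|\ge2\theta$ for all $t$ whenever $\rho\le8/5$ and $|\varphi-\pi|\le\kappa_0$. On this set $f$ is continuous and $f(\rho,\pi-u)=-f(\rho,\pi+u)$. For every $\kappa\in(0,\kappa_0]$ there is $f_\kappa>0$ such that
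\[
\max_{0\le u\le\kappa}|f(\rho,\pi+u)|\ge f_\kappa\qquad\text{for all }\rho\in[0,8/5].
\]
\end{lem}

\section{The existence of invariant curves.}\label{sec:kam}

We use Moser's twist theorem in the following form \cite[\S\S32--33]{SM}.

\begin{thm}\label{thm:moser}
For every $r>0$ there is $\Theta_0>0$ with the following property. Let $y_0\in\mathbb R$, and let $(\gamma,y)\mapsto(\gamma+y+g_1,\,y+g_2)$ be a real analytic map of the cylinder, with $g_1,g_2$ holomorphic and bounded by $\Theta_0$ on $|\im\gamma|<r$, $|y-y_0|<r$. Assume that every closed curve $y=y(\gamma)$ in the real part of this domain meets its image. Then the map has an invariant closed curve $y=y(\gamma)$ in this domain.
\end{thm}

The constant $\Theta_0$ is uniform in $y_0$, because only $y_0$ modulo $2\pi$ matters.

\begin{thm}\label{thm:barrier}
For every $\rho_*<1$ and $\eta>0$ there is $K$ such that the following holds for all $\mu$ and $C$. Suppose that at the time $0$ the elements of a solution satisfy
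\[
e\le\rho_*|a-1|,\qquad \nu\ge K,\qquad \mu\nu^5(e+\mu\nu^2)\le1/K .
\]
Then the solution exists for all time, its indices at any two oppositions differ by at most $\eta$, and
\[
|a(t)-a(0)|+|e(t)-e(0)|\le\eta\,\nu(0)^{-3/2}\qquad\text{for all }t\in\mathbb R .
\]
\end{thm}

\begin{proof}
Let $N=\nu(0)$ and assume $\eta<1$. The hypothesis gives $\mu N^{7/2}\le K^{-1/2}$, so $\eps\log N=o(1)$. Fix $\rho_1\in(\rho_*,1)$.

\emph{Step 1: real passages.} At a point with index $N(1+o(1))$ and $|\zeta|\le\rho_1d$ we have $|\xi_1|\ge(1-\rho_1-o(1))d$. So, for a suitable $\theta$, Lemma~\ref{lem:drift}(a) applies during a whole passage, forwards or backwards. The solution therefore reaches an opposition $\zeta_0$, where $n=n_0$, with
\[
n_0=N(1+o(1)),\qquad |\zeta_0|\le(\rho_*+o(1))d,\qquad \mu N^5|\zeta_0|=o(1).
\]
Also $P$ is defined and continuous on the part of $\Sigma$ where $|n-n_0|\le\eta$.

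\emph{Step 2: complex passages.} Let $n_1=n_0\pm\eta/2$, and suppose that the value $n_1+\eta/2$ of $n$ is attained for some $\Gamma\ge0$. Let $b$ be the value of $|\zeta|$ at $n=n_1$. Then
\[
\sqrt\eta\,N^{-3/2}\lesssim b\le|\zeta_0|+O(N^{-3/2}),
\]
and consequently
\[
\Theta:=\mu N^5b+\mu N^3\log N+\mu N^2/b=o(1).
\]
Let $r>0$ be small, depending on $\eta$ and $\rho_*$. Keep $s$ real, and let $\nu,\Gamma,\gamma$ be complex with
\begin{equation}\label{eq:cdom}
|\nu-N|\le rN,\qquad |2\Gamma-b^2|\le\sqrt r\,b^2,\qquad |\im\gamma|\le10r .
\end{equation}
The analytic continuations of $\xi_1,\xi_2$ differ by $O(\sqrt r\,d)$ from their values at a real point with $\nu=N$ and $|\zeta|=b$. At such a point $|\xi|\gtrsim D$. Hence, for small $r$, the function $U$ is holomorphic on (\ref{eq:cdom}), formula (\ref{eq:dtds}) holds, and
\[
U=O(D^{-1}),\qquad U_\gamma=O(b/D^2),\qquad U_\Gamma=O(1/(bD^2)).
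\]

Start at $s=-\pi$ with $|n-n_1|<r$ and $|\im\gamma|<r$. Equation (\ref{eq:energy}) determines the initial index $\nu=n+O(\eps)$ holomorphically, by contraction. For small $r$ the initial point satisfies $|2\Gamma-b^2|\le\frac12\sqrt r\,b^2$. As long as (\ref{eq:cdom}) holds, $d\Gamma/ds=O(\mu Nb/D^2)$, so $\Gamma$ changes by $O(\mu N^2b)=o(b^2)$. With $n$ denoting the initial value, (\ref{eq:energy}) then gives
\[
\nu(s)=n+O(\mu N^5b+\mu N^3/D).
\]
Since $b\lesssim1/N$, it follows that
\[
\frac{d\gamma}{ds}=(1-\mu U_\Gamma)\frac{dt}{ds}
=n+O\Bigl(\mu N^5b+\frac{\mu N^3}D+\frac{\mu N}{bD^2}\Bigr).
\]
Hence $\gamma(s)=\gamma(-\pi)+(s+\pi)n+O(\Theta)$. These bounds keep the solution strictly inside (\ref{eq:cdom}) up to $s=\pi$. In the coordinates $\gamma$ and $y=2\pi n$ we get, holomorphically,
\[
P(\gamma,y)=(\gamma+y+O(\Theta),\ y+O(\Theta)).
\]

The integral of $L\,d\lambda+\Gamma\,d\gamma$ over a loop in an energy level is preserved when the loop slides along orbits. On $\Sigma$ it is the area enclosed in the $\zeta$-plane. So a Jordan curve around $0$ and its image enclose equal areas, and they meet. By Theorem~\ref{thm:moser}, $P$ has an invariant curve around $0$ in $|n-n_1|<\eta/4$.

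\emph{Step 3: confinement.} Step 2 always applies to $n_1=n_0-\eta/2$. It applies to $n_1=n_0+\eta/2$ if the value $n_0+\eta$ is attained. Thus $\zeta_0$ lies in an annulus or a disc that is bounded by invariant curves and on which $|n-n_0|\le\eta$. The map $P$ is continuous and injective on this set, so it maps the set onto itself.

At all oppositions, therefore, $\nu=n_0+O(\eta)$, $L$ varies by $O(\eta N^{-2})$, and $|\zeta|$ varies by $O(\sqrt\eta\,N^{-3/2})$. Between oppositions, $L$ and $|\zeta|$ change by $O(\mu N^2)=o(N^{-3/2})$. Since $\eta$ was arbitrary, the theorem follows.
\end{proof}

\section{Symbolic dynamics and symmetric periodic orbits.}\label{sec:sym}

Fix $\eta\in(0,1/10]$ and a large $K$. A \emph{symbol} is a resonance $v=(\sigma,p)$, $p\ge2$, for which $e_p$ exists. Let $\Sigma_v$ be the set of oppositions on the side $\sigma$ with $|m-p|\le3/4$.

\begin{defn}
The symbol $(\sigma,p)$ is \emph{overlapped} if
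\[
\mu p^3\le1/K,\qquad K\mu p^2\le e_p\le\tfrac32|a_p-1|,\qquad \K_p:=\mu p^5e_p\ge K .
\]
It is \emph{crossing} if $C=3-\delta^2$, $K\mu^{1/3}\le\delta\le1/K$ and $\delta\le|a_p-1|\le(2-\eta)\delta$.

The graph $\mathcal G$ has the overlapped and the crossing symbols as vertices. There is a \emph{distant arrow} from an overlapped symbol $(\sigma,p)$ to every vertex $(\sigma,p')$ with $|p'-p|\le\K_p/K$. There is a \emph{close arrow} from every crossing symbol to every crossing symbol, on either side.
\end{defn}

For every vertex, $p\gtrsim K$ and $\mu p^3\lesssim1/K$. In the overlapped case this follows from $K\le\K_p\lesssim\mu p^4\le p/K$. We also have
\begin{equation}\label{eq:onSv}
\nu=p(1+o(1)),\qquad |\zeta|=e_p(1+o(1))\qquad\text{on }\Sigma_v .
\end{equation}
Indeed, $n=p+O(1+\mu p^3\log p)$ on $\Sigma_v$, so $2\Gamma$ differs from $2\Phi(p)-(C-3)$ by $O(p^{-3}+\mu\log p)$. This is $o(e_p^2)$. For a crossing symbol the reason is that $e_p\asymp1/p$. For an overlapped symbol we have $e_p^2\ge K^2p^{-3}$ and $e_p^2\ge K^2\mu^2p^4$, and hence also $e_p^2\ge K^2\mu p^{1/2}$. In particular $\Sigma_v$ is an annulus around $0$.

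\begin{defn}
A curve in $\Sigma_v$ \emph{crosses} an arc $J$ of the circle if $\varphi$ runs along it through $J$, from one end to the other. A curve in $\Sigma_v$ is \emph{radial} if $m$ runs from one end of $[p-\frac34,p+\frac34]$ to the other while $\psi$ stays in an arc of length $1/2$.
\end{defn}

\begin{lem}\label{lem:cover}
If $K$ is large enough, then for every arrow $v\to v'$ there are an arc $J$ of length at most $1/2$ and a compact set $S\subset\Sigma_v$ with the following properties.
\begin{enumerate}
\item Orbits from $S$ reach the next opposition without collision, and $P$ is continuous on $S$.
\item Every curve in $\Sigma_v$ that crosses $J$ has a subcurve in $S$ whose image is radial in $\Sigma_{v'}$.
\item If the arrow is distant, then $\varphi$ and $\psi^+$ are within $\eta$ of $\pi$ on $S$.
\end{enumerate}
\end{lem}

We prove the lemma separately for the two kinds of arrows.

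\subsection{Distant arrows.}

Let $\kappa=\min(\eta/2,\kappa_0)$ and $\rho_p=\frac32pe_p\le\frac32+o(1)$. By Lemma~\ref{lem:kick} there is $u\in(0,\kappa]$ with $|f(\rho_p,\pi\pm u)|\ge f_\kappa$, and these two values of $f$ have opposite signs. Put $J=[\pi-u,\pi+u]$ and $S=\Sigma_v\cap\{\varphi\in J\}$.

On $S$, Lemma~\ref{lem:passage} applies with $T=\infty$. By (\ref{eq:onSv}) we have $|z|=\rho_p(1+o(1))\gtrsim K\eps$. Since $dm/d\Gamma=-3p^3(1+o(1))$, parts (b) and (c) of that lemma give
\[
\psi^+=\varphi+o(1),\qquad m^+-m=-\tfrac{27}4\,\K_p\,\bigl(f(\rho_p,\varphi)+o(1)\bigr).
\]
At the two ends of $J$, the numbers $m^+-p$ have opposite signs and modulus at least $6f_\kappa\K_p-1$. For large $K$ this exceeds $\K_p/K+1$, because $\K_p\ge K$. So along a curve crossing $J$ the function $m^+$ takes both values $p'\pm\frac34$, while $\psi^+$ stays within $\eta$ of $\pi$. This proves the lemma for distant arrows. \qed

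\subsection{Close arrows.}

Put $Z=(q-1)/\delta$. In this scale the limit curves become $X\chi_z$, with $X=\sigma d/\delta$. They solve $\ddot Z+2i\dot Z=3\re Z$ and satisfy
\begin{equation}\label{eq:integrals}
X=2\im\dot Z+4\re Z,\qquad |\dot Z|^2-3(\re Z)^2=X^2(|z|^2-\tfrac34).
\end{equation}
Every solution for which the first expression is nonzero is of this form, after a shift of time. We choose constants in the order $\eta\gg\kappa\gg r>0$, and $K$ last. In this subsection the constants in $O(r)$ and $O(\kappa)$ depend only on $\eta$.

\emph{Step 1: limit curves through Jupiter.} Let $E_\alpha$ be the solution with $Z(0)=0$ and $\dot Z(0)=e^{i\alpha}$. It has $X=2\sin\alpha$. With $u=\cos\alpha$ and $t=2\tau$,
\[
\re E_\alpha=2\sin\tau\,(X\sin\tau+u\cos\tau),\qquad
\im E_\alpha=X(2\sin2\tau-3\tau)-4u\sin^2\tau .
\]
We claim that $E_\alpha(t)\ne0$ for $t\ne0$ if $|X|\ge1/2$. If $\sin\tau=0$, then $\im E_\alpha=-3X\tau\ne0$. Otherwise $E_\alpha=0$ requires $\tan\tau=-u/X$ and $4\tan\tau=3\tau$. The second equation forces $|\tau|>\pi$, hence $|\tan\tau|>2\ge|u/X|$, which contradicts the first.

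Choose $\alpha$ and $\alpha'$ by
\[
2\sin\alpha=\frac{2\sigma}{3p\delta},\quad \sin\alpha\cos\alpha>0,\qquad
2\sin\alpha'=\frac{2\sigma'}{3p'\delta},\quad \sin\alpha'\cos\alpha'<0 .
\]
Both angles stay away from the multiples of $\pi/2$, by an amount depending only on $\eta$. So $\alpha'-\alpha$ stays away from the multiples of $\pi$.

\emph{Step 2: the approach.} By (\ref{eq:integrals}), $E_\alpha$ is a limit curve with $z=\rho e^{i\varphi_*}$, where $\rho=(X^{-2}+\frac34)^{1/2}<1.4$. By (\ref{eq:tiss}) and (\ref{eq:onSv}), the points of $\Sigma_v$ have these values of $X$ and $|z|$ up to $o(1)$. Put $J=[\varphi_*-r^2,\varphi_*+r^2]$.

The limit curves with phases in $J$ are translates of $E_\alpha$ by $O(r^2)$ in the imaginary direction. This direction is transverse to $E_\alpha$ at $0$. By Step 1 and Lemma~\ref{lem:passage}(a), every orbit from $\Sigma_v\cap\{\varphi\in J\}$ first enters the disc $|Z|\le r$ with
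\[
Z=-re^{i\alpha}+O(r^2),\qquad \dot Z=e^{i\alpha}+O(r).
\]
At the two ends of $J$ the limit curves pass on opposite sides of $0$, at a distance of order $r^2$. For these phases Lemma~\ref{lem:passage}(a), with $\theta$ of order $r^2$, applies throughout the disc. So $\arg Z$ changes in the disc by $\pi+O(r)$ at one end of $J$ and by $-\pi+O(r)$ at the other.

\emph{Step 3: the flyby.} Let $\eps'=\mu/\delta^3=o(1)$. In the disc, (\ref{eq:motion}) and the Jacobi integral give
\[
\ddot Z+2i\dot Z=-\eps'\frac{Z}{|Z|^3}+O(|Z|),\qquad
|\dot Z|^2=1+\frac{2\eps'}{|Z|}+O(r^2)+o(1).
\]
For the moment, continue orbits through collisions by the Levi-Civita regularization, in which the flow is smooth in the variable $\sqrt Z$. With $G=\im(\bar Z\dot Z)$ we obtain
\[
\frac{d^2}{dt^2}\frac{|Z|^2}2=1+\frac{\eps'}{|Z|}+O(r)\ge\frac12,\qquad
\frac d{dt}\bigl(G+|Z|^2\bigr)=O(|Z|^2).
\]
The functions $\frac d{dt}|Z|^2$ and $G$ tend to $0$ at a collision. By the first formula, each orbit leaves the disc transversally after a time $O(r)$. Write the exit point as $re^{i\beta}$. By the second formula $G=O(r^2)$ there, as it was at the entry. Hence the exit velocity is $e^{i\beta}+O(r)$.

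On a collision orbit, $|Z|$ is monotone on each side of the collision. The second formula then gives $G=O(|Z|^2)$, so $\frac d{dt}\arg Z=O(1)$. Such an orbit leaves the collision along the ray on which it arrived. Therefore
\begin{equation}\label{eq:back}
\beta=\alpha+\pi+O(r)\pmod{2\pi}\qquad\text{on collision orbits.}
\end{equation}

Now take a curve crossing $J$. The exit value of $\sqrt Z$ depends continuously on the point of the curve. By Step 2, its arguments at the two ends differ by $\pi+O(r)$ modulo $2\pi$. So a continuous determination of $\beta$ changes along the curve by an odd multiple of $2\pi$, up to $O(r)$. At both ends $\beta=\alpha+O(r)$ modulo $2\pi$. Consequently there is a subcurve along which $\beta$ runs through the arc $I=[\alpha'-\kappa,\alpha'+\kappa]$.

Let $S$ be the compact set of points of $\Sigma_v$ with $\varphi\in J$ and $\beta\in I$. By (\ref{eq:back}) and the choice of $\alpha'$, no orbit from $S$ has a collision in the disc.

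\emph{Step 4: the departure.} For $\beta\in I$ the exit state is within $O(r)$ of $(0,e^{i\beta})$. By (\ref{eq:xi}) and (\ref{eq:integrals}), the comet is then on the side $\sigma'$, with $s=O(\delta)$ and index
\[
N'=\frac{1+O(r)}{3\delta|\sin\beta|}.
\]
Its amplitude $z$, as defined in Lemma~\ref{lem:passage}, is within $O(\kappa)$ of the amplitude of $E_{\alpha'}$, so $1<|z|<8/5$.

The corresponding limit curve first moves almost radially outwards. Afterwards it is $O(r)$-close to $E_\beta$ on bounded time intervals, and it is far from $0$ for large times. By Step 1 it stays outside the disc of radius $r/2$. So Lemma~\ref{lem:passage}(b) applies. It shows that $P$ is defined on $S$, that $\psi^+$ varies on $S$ by $O(\kappa)$, and that $m^+=N'(1+o(1))$. All crossings of the circle $|Z|=r$ and of $\Sigma$ are transverse, so $P$ is continuous on $S$.

Since $\cos\alpha'$ is bounded away from $0$ and $r\ll\kappa$, the values of $m^+-p'$ at the two ends of $I$ have opposite signs and modulus $\gtrsim\kappa p'$, which exceeds $1$. Hence the image of the subcurve from Step 3 contains a radial curve in $\Sigma_{v'}$. This completes the proof of Lemma~\ref{lem:cover}. \qed

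\subsection{Orbits with a prescribed itinerary.}

\begin{thm}\label{thm:sym}
For every $\eta\in(0,1/10]$ there is $K$ such that the following holds for all $\mu$ and $C$.

\noindent{\bf arbitrary itineraries:} For every bi-infinite path $\dots\to v_j\to v_{j+1}\to\dots$ in $\mathcal G$, with $v_j=(\sigma_j,p_j)$, there is a solution without collisions whose $j$-th opposition lies in $\Sigma_{v_j}$ for all $j$. If both arrows at $v_j$ are distant, then $|m-p_j|\le\eta$ at this opposition.

\noindent{\bf symmetric periodic orbits:} For every finite path $v_0\to\dots\to v_k$, $k\ge1$, there is an $R$-symmetric periodic solution without collisions whose oppositions follow the periodic sequence $v_0,v_1,\dots,v_k,v_{k-1},\dots,v_1,v_0,\dots$
\end{thm}

\begin{proof}
Let $J_j,S_j$ be given by Lemma~\ref{lem:cover} for the arrow $v_j\to v_{j+1}$. We use three facts.
\begin{enumerate}
\item[(i)] Along a radial curve, $\varphi=\psi+2\pi m$ changes by at least $3\pi-\frac12$. So the curve has a subcurve crossing any given arc of length at most $1/2$.
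\item[(ii)] Along a radial curve, $\arg(\sigma\zeta)=\psi+\pi m$ changes by more than $\pi$. So the curve meets $\Fix(R)$.
\item[(iii)] The real axis meets $\Sigma_v$ in two segments, on which $\varphi=\pi m$ and $\varphi=\pi m+\pi$. These phases cover the arcs of length $3\pi/2$ centered at $0$ and at $\pi$. So any arc of length at most $1/2$ is crossed by a subsegment.
\end{enumerate}

Given a finite path, use (iii) to choose a segment of $\Fix(R)\cap\Sigma_{v_0}$ crossing $J_0$. Apply Lemma~\ref{lem:cover} and (i) repeatedly. This gives a subsegment whose $j$-th image lies in $S_j$ for $j<k$ and whose $k$-th image is radial in $\Sigma_{v_k}$. By (ii), one of its points returns to $\Fix(R)$ after $k$ steps. Its orbit is periodic and symmetric. Since $R$ preserves each $\Sigma_v$, it has the stated itinerary.

For a bi-infinite path, the same construction gives, for each $k$, points $\zeta_j\in S_j$, $|j|\le k$, with $P(\zeta_j)=\zeta_{j+1}$ for $-k\le j<k$. The sets $S_j$ are compact and $P$ is continuous on them, so a diagonal argument gives a bi-infinite orbit.

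If both arrows at $v_j$ are distant, then $\varphi$ and $\psi$ are within $\eta$ of $\pi$ at $\zeta_j$. Since $2\pi m=\varphi-\psi$, the number $m$ is within $\eta$ of an integer. As $|m-p_j|\le3/4$, this integer is $p_j$.
\end{proof}

\section{Resonance transitions.}\label{sec:zone}

We say that a comet \emph{can move freely} in a set of resonances if the following holds. For every bi-infinite sequence $(v_j)$ in the set and all positive integers $k_j$, some solution without collisions visits the sets $\Sigma_{v_j}$ in this order and spends at least $k_j$ consecutive oppositions in $\Sigma_{v_j}$. Moreover, for every finite sequence some $R$-symmetric periodic solution does so.

\begin{thm}\label{thm:zone}
There are $A>1$ and $c_0>0$ such that the following holds for $0<\mu\le c_0$ and $C\ge3-c_0$. Put $\delta=|C-3|^{1/2}$ and
\[
W=\mu^{1/4}\ \text{ if }C\ge3,\qquad W=\max(\mu^{1/4},\delta)\ \text{ if }C<3 .
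\]
\begin{enumerate}
\item A solution with $\bigl||q|-1\bigr|\le W$ at some time satisfies $\bigl||q|-1\bigr|<AW$ at all times, even if it is continued through collisions.
\item On each side, a comet can move freely in the set of all resonances with
\[
A\max(\mu^{1/3},\delta)\le|a_p-1|\le\mu^{1/4}/A .
\]
\item If $C<3$ and $\delta\ge A\mu^{1/3}$, a comet can move freely in the set of all interior and exterior resonances with
\[
\delta\le|a_p-1|\le\max(1.9\,\delta,\ \mu^{1/4}/A).
\]
\end{enumerate}
\end{thm}

\begin{proof}
We choose $A\ge100$ large, and then $c_0$ so small that $\ell=AW$ is small.

For the first assertion, suppose that $\bigl||q|-1\bigr|=\ell$ at some time. There $|U|\lesssim1/\ell$, and $\mu/\ell\le\ell^3$. Since $3-C\le W^2$, the Jacobi integral gives $|\dot q|\lesssim\ell$. So the osculating orbit is direct, with $e,|a-1|\lesssim\ell$. By (\ref{eq:energy}),
\[
e^2\le\tfrac34(a-1)^2+\ell^2/A^2+O(\ell^3).
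\]
Together with $\ell\le|a-1|+ae$, this gives $|a-1|\ge\ell/2$ and $e\le0.87\,|a-1|$. Thus $\nu\asymp1/\ell$ and $\mu\nu^5(e+\mu\nu^2)\lesssim A^{-4}$. For large $A$ and small $\ell$, Theorem~\ref{thm:barrier} applies with $\rho_*=0.87$ and $\eta=1$. It shows that the solution exists for all time and that
\[
\bigl||q(t)|-1\bigr|\ge|a(t)-1|-a(t)e(t)\ge0.065\,\ell-O(\ell^{3/2})>W .
\]
So a solution that comes within $W$ of the unit circle never reaches the distance $\ell$.

For the other assertions, take $K$ from Theorem~\ref{thm:sym} with $\eta=1/10$. By (\ref{eq:tiss}), every resonance in the second assertion has $e_p\asymp1/p$ and $e_p\le\frac32|a_p-1|$. It also has $\mu p^3\lesssim A^{-3}$ and $\K_p\gtrsim A^4$. For large $A$ it is therefore overlapped, with distant arrows to itself and to its neighbors in the set. Any two of these resonances on one side are joined by a path in $\mathcal G$, and Theorem~\ref{thm:sym} applies.

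In the third assertion, the resonances with $|a_p-1|\le1.9\,\delta$ are crossing, and any two of them are joined by a close arrow. If $\mu^{1/4}/A>1.9\,\delta$, then by (\ref{eq:tiss}) all resonances in the set have $e_p\asymp1/p$ and $e_p\le1.4\,|a_p-1|$. As before they are overlapped, so each is joined in both directions to a crossing one. Theorem~\ref{thm:sym} applies again.
\end{proof}

\begin{rem}
For $C=3+O(\mu^{2/3})$, the set in the second assertion contains of the order of $\mu^{-1/3}$ resonances. It extends from $|a-1|\asymp\mu^{1/3}$ to $|a-1|\asymp\mu^{1/4}$, so the exponent in the first assertion is optimal. The first assertion covers every orbit that enters Jupiter's Hill sphere. It also covers every orbit asymptotic to a Lyapunov orbit of size $O(\mu^{1/3})$. Such orbits can reach only resonances with $p\gtrsim\mu^{-1/4}$. In particular, they cannot reach the resonances $3:2$, $5:3$, $1:2$, $2:3$ of \cite{WZ2} when $\mu$ is small enough.
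\end{rem}

\begin{rem}
If $C=3-\delta^2$ with $\delta\to0$ and $\delta/\mu^{1/4}\to\infty$, the edge of the zone lies at $|a-1|=(2+o(1))\delta$. Indeed, Theorem~\ref{thm:sym} joins all resonances with $\delta\le|a_p-1|\le(2-\eta)\delta$. At an opposition with small $|a-1|\ge(2+\eta)\delta$, relation (\ref{eq:energy}) gives $e\le\rho_*|a-1|$ with $\rho_*=\rho_*(\eta)<1$, and Theorem~\ref{thm:barrier} applies.
\end{rem}

\begin{rem}
We have not analyzed the region within a bounded number of Hill radii of Jupiter when $|C-3|\lesssim\mu^{2/3}$, where no small parameter remains. So we do not prove that the Lyapunov orbits are joined to each other or to the zone above, or that the two sides are joined for $C>3-A\mu^{2/3}$. Our constants are not computed, and the theorems do not cover the particular value of $\mu$ in \cite{WZ2}.
\end{rem}

\section{Appendix. The kick function.}

\begin{proof}[Proof of Lemma~\ref{lem:kick}]
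For $\varphi=\pi$ we have $\im\chi_z(t)=-\frac32t-2\rho\sin t$. If $\rho\le8/5$, this vanishes only at $t=0$, where $\chi_z=1+\rho$. Compactness gives $\theta$ and $\kappa_0$.

The integrand of $f$ is $O(t^{-2})$, also for slightly complex $\varphi$. So $f$ is continuous, and it is analytic in $\varphi$ as long as $\chi_z$ avoids $0$. The substitution $t\to-t$ shows that $f$ is odd in $\varphi$. By periodicity it is also odd about $\pi$.

It remains to prove that, for each $\rho$, the function $f(\rho,\cdot)$ does not vanish identically on the maximal interval around $\pi$ on which it is defined. Then $\max_{0\le u\le\kappa}|f(\rho,\pi+u)|$ is a positive continuous function of $\rho$, and the lemma follows.

\emph{The case $\rho\ge1$.} The limit curve meets the imaginary axis, and changing $\varphi$ translates it along this axis. So the interval has an end point, at which the curve passes through $0$. On the interval, the function
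\[
M(\varphi)=\int_{\mathbb R}\bigl(V(\chi_z(t))-V(\chi_0(t))\bigr)\,dt
\]
satisfies $M'=\rho f$. At the end point the integral of $V$ diverges near the collision, while the tails of $M$ remain bounded. By Fatou's lemma $M\to+\infty$ there. Hence $f\not\equiv0$.

\emph{The case $\rho<1$.} Now $f$ is defined on the whole circle, and we show that its first Fourier coefficient is not zero. A formula for such coefficients in terms of Bessel functions appears in \cite{HL}. Put $x=t+\varphi$, so that
\[
\xi_1=1-\rho\cos x,\qquad \xi_2=\tfrac32(\varphi-x)+2\rho\sin x .
\]
The integrand is invariant under $(x,\varphi)\mapsto(x+2\pi,\varphi+2\pi)$. We may therefore integrate over $x\in[0,2\pi]$ and $\varphi\in\mathbb R$, and then replace $\varphi$ by $\xi_2$:
\[
\int_0^{2\pi}fe^{-i\varphi}d\varphi=\frac23\int_0^{2\pi}e^{-ix+\frac43i\rho\sin x}
\int_{\mathbb R}(V_1\sin x+2V_2\cos x)\,e^{-\frac23i\xi_2}\,d\xi_2\,dx .
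\]
We use the identity $\int_{\mathbb R}Ve^{-ik\xi_2}d\xi_2=2\int_0^\infty e^{-k\xi_1\cosh\tau}d\tau$, valid for $k,\xi_1>0$. Put
\[
g=\tfrac23\cosh\tau,\qquad g_\pm=\tfrac12\bigl(g\pm\tfrac43\bigr),\qquad
Y(x)=g\cos x+\tfrac43i\sin x=g_+e^{ix}+g_-e^{-ix}.
\]
Then
\begin{align*}
\int_0^{2\pi}fe^{-i\varphi}d\varphi
&=\frac43\int_0^\infty e^{-g}\int_0^{2\pi}e^{-ix}e^{\rho Y(x)}Y'(x)\,dx\,d\tau\\
&=\frac{8\pi i}3\int_0^\infty e^{-g}g_+\sum_{j\ge0}\frac{(\rho^2g_+g_-)^j}{j!\,(j+1)!}\,d\tau .
\end{align*}
Since $g\ge2/3$, we have $g_+g_-\ge-1/3$. The series is therefore at least $1-\frac16$, and the Fourier coefficient is not zero.
\end{proof}

\begin{thebibliography}{KLMR}
\bibitem[AA]{AA} S. Aubry, G. Abramovici, \emph{Chaotic trajectories in the standard map. The concept of anti-integrability}, Physica D 43 (1990), 199--219.
\bibitem[BM]{BM} S. V. Bolotin, R. S. MacKay, \emph{Periodic and chaotic trajectories of the second species for the $n$-centre problem}, Celestial Mech. Dynam. Astronom. 77 (2000), 49--75.
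\bibitem[Ch]{Ch} B. V. Chirikov, \emph{A universal instability of many-dimensional oscillator systems}, Phys. Rep. 52 (1979), 263--379.
\bibitem[DQT]{DQT} M. Duncan, T. Quinn, S. Tremaine, \emph{The long-term evolution of orbits in the solar system: a mapping approach}, Icarus 82 (1989), 402--418.
\bibitem[FG]{FG} J. F\'ejoz, M. Guardia, \emph{A remark on the onset of resonance overlap}, Regul. Chaotic Dyn. 28 (2023).
\bibitem[FNS]{FNS} J. Font, A. Nunes, C. Sim\'o, \emph{Consecutive quasi-collisions in the planar circular RTBP}, Nonlinearity 15 (2002), 115--142.
\bibitem[GK]{GK} J. Galante, V. Kaloshin, \emph{Destruction of invariant curves in the restricted circular planar three-body problem by using comparison of action}, Duke Math. J. 159 (2011), 275--327.
\bibitem[GLS]{GLS} M. Guardia, J. Lamas, T. M. Seara, \emph{Second-species dynamics in the restricted planar circular three body problem: chaos, final motions and periodic orbits}, arXiv:2512.20430.
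\bibitem[HL]{HL} S. Hadden, Y. Lithwick, \emph{A criterion for the onset of chaos in systems of two eccentric planets}, Astron. J. 156 (2018), 95.
\bibitem[HP]{HP} M. H\'enon, J.-M. Petit, \emph{Series expansions for encounter-type solutions of Hill's problem}, Celestial Mech. 38 (1986), 67--100.
\bibitem[KLMR]{KLMR} W. S. Koon, M. W. Lo, J. E. Marsden, S. D. Ross, \emph{Heteroclinic connections between periodic orbits and resonance transitions in celestial mechanics}, Chaos 10 (2000), 427--469.
\bibitem[LMS]{LMS} J. Llibre, R. Mart\'inez, C. Sim\'o, \emph{Transversality of the invariant manifolds associated to the Lyapunov family of periodic orbits near $L_2$ in the restricted three-body problem}, J. Differential Equations 58 (1985), 104--156.
\bibitem[LS]{LS} L. Liu, P. A. S. Salom\~ao, \emph{The dynamics through the first two Lagrange necks in the small-mass restricted three-body problem}, arXiv:2611.09034.
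\bibitem[MW]{MW} A. J. Mustill, M. C. Wyatt, \emph{Dependence of a planet's chaotic zone on particle eccentricity: the shape of debris disc inner edges}, Mon. Not. R. Astron. Soc. 419 (2012), 3074--3080.
\bibitem[SM]{SM} C. L. Siegel, J. K. Moser, \emph{Lectures on Celestial Mechanics}, Springer, 1971.
\bibitem[W]{W} J. Wisdom, \emph{The resonance overlap criterion and the onset of stochastic behavior in the restricted three-body problem}, Astron. J. 85 (1980), 1122--1133.
\bibitem[WZ]{WZ} D. Wilczak, P. Zgliczy\'nski, \emph{Heteroclinic connections between periodic orbits in planar restricted circular three-body problem -- a computer assisted proof}, Comm. Math. Phys. 234 (2003), 37--75.
\bibitem[WZ2]{WZ2} D. Wilczak, P. Zgliczy\'nski, \emph{Heteroclinic connections between periodic orbits in planar restricted circular three body problem. Part II}, Comm. Math. Phys. 259 (2005), 561--576.
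\end{thebibliography}

\end{document}
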